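\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\alb}{\mathfrak{alb}}
\newcommand{\Alb}{\mathfrak{Alb}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\perf}{\mathrm{perf}}

\begin{document}

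\title[Inseparable polarized endomorphisms]
{Inseparable polarized endomorphisms of normal projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a $q$-polarized endomorphism of a normal projective variety $X$ in characteristic $p>0$. We make no assumption on the separability of $f$, on the singularities or dimension of $X$, or on $p$.

Suppose $q$ is not a power of $p$. We prove that if $X$ is not uniruled, then it is universally homeomorphic to a quasi-\'etale quotient of an abelian variety. In general, $X$ is an equivariant tower of rationally chain connected fibrations over such a variety.

Suppose $q$ is a power of $p$. We construct a quotient of $X$ which is defined over $\FF_q$ and on which $f$ acts as the Frobenius. For each $m$, the $m$-canonical map of some purely inseparable cover of $X$ is constant along the fibres of this quotient.

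The main tool is an inequality which replaces the ramification formula for inseparable morphisms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, the base field $k$ is algebraically closed of characteristic $p>0$.

Let $X$ be a normal projective variety and $q>1$ an integer. A surjective endomorphism $f$ of $X$ is \emph{numerically $q$-polarized} if $f^*H\equiv qH$ for an ample Cartier divisor $H$. This includes the \emph{$q$-polarized} case $f^*H\sim qH$. We call $X$ \emph{$Q$-abelian} if it has a finite cover by an abelian variety which is quasi-\'etale, i.e.\ \'etale in codimension one.

In characteristic $0$, a non-uniruled $X$ with a polarized endomorphism is $Q$-abelian. This was proved by Fakhruddin \cite[Theorem 4.2]{Fa} for smooth $X$ with $\kappa(X)\ge0$, conjectured in general by Nakayama and Zhang \cite{NZ}, and completed by Greb, Kebekus and Peternell \cite[Theorem 1.21]{GKP}. It is the basis of the structure theory of \cite{MZ}.

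In characteristic $p$, Cascini, Meng and Zhang asked for the analogue when $f$ is separable and $K_X$ is pseudo-effective. They proved it for surfaces when $p>5$ and $p$ does not divide the degree of the Galois closure of $f$ (cf.~\cite[Question 1.3 and Theorem 1.5]{CMZ}). Rai \cite{Rai} treated separable $f$ when $X$ is smooth, $\kappa(X)\ge 0$ and the fundamental group is virtually abelian. Both works start from the formula $K_X=f^*K_X+R_f$, which is not available for inseparable $f$.

Some restriction is needed, since every projective variety over $\FF_q$ has a $q$-polarized endomorphism, its Frobenius. Our main theorem says that it is enough to exclude the degrees that a Frobenius can have.

\begin{theorem}\label{thm-main}
Let $f$ be a numerically $q$-polarized endomorphism of a non-uniruled normal projective variety $X$. Suppose $q$ is not a power of $p$. Then the following hold.
\begin{itemize}
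\item[(1)] There are a quasi-\'etale cover $X'\to X$ and a universal homeomorphism $X'\to A$ onto an abelian variety, such that a positive power of $f$ lifts to $X'$ and descends to $A$.
\item[(2)] There is a universal homeomorphism from $X$ onto a $Q$-abelian variety.
\end{itemize}
\end{theorem}

The homeomorphisms cannot be omitted: $K_X$ can even be ample (cf.~Remark \ref{rmk-ample}). For uniruled $X$, we deduce the following.

\begin{theorem}\label{thm-tower}
Let $f$ be a numerically $q$-polarized endomorphism of a normal projective variety $X$, with $q$ not a power of $p$. Then there are dominant rational maps of normal projective varieties
$$X=X_1\dashrightarrow X_2\dashrightarrow\cdots\dashrightarrow X_r$$
with rationally chain connected general fibres, such that $f$ descends to a numerically $q$-polarized endomorphism of each $X_i$, and $X_r$ has a universal homeomorphism onto a $Q$-abelian variety (possibly a point).
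\end{theorem}

When $q$ is a power of $p$, we show that the Frobenius accounts for the pluricanonical maps, up to purely inseparable covers. This corresponds to the fact that, in characteristic $0$, an endomorphism acts with finite order on the base of the Iitaka fibration.

\begin{theorem}\label{thm-frob}
Let $f$ be a numerically $q$-polarized endomorphism of a normal projective variety $X$, with $q$ a power of $p$. Then there are a normal projective variety $Y_0$ over $\FF_q$ and a dominant rational map $X\dashrightarrow Y:=Y_0\otimes k$ with the following properties.
\begin{itemize}
\item[(1)] $f$ descends to the $q$-Frobenius endomorphism of $Y$. If $\dim(Y)=\dim(X)$, then $X\dashrightarrow Y$ is a morphism and a universal homeomorphism.
\item[(2)] For every $m\ge1$, there is a universal homeomorphism $X'\to X$ from a normal projective variety, such that every ratio of sections of $mK_{X'}$ is constant on the general fibres of $X'\dashrightarrow Y$.
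\item[(3)] If $\dim(X)=2$, then for some such $X'$ a resolution of $X'$ has Kodaira dimension at most $\dim(Y)$.
\end{itemize}
\end{theorem}

Theorem \ref{thm-frob} falls short of a classification when $q$ is a power of $p$. We leave the next question open; see Remark \ref{rmk-mixed} for an example which mixes the Frobenius with isogenies in a non-constant family.

\begin{question}
In Theorem \ref{thm-frob}, suppose $X$ is not uniruled. Is the normalized general fibre of $X\dashrightarrow Y$ universally homeomorphic to a $Q$-abelian variety?
\end{question}

All the above results rest on a substitute for the ramification formula. Here $L_{\max}$ is the largest slope in the limit of Frobenius pullbacks, normalized as in \ref{slopes}.

\begin{theorem}\label{thm-ineq}
Let $h_j:Y_j\to X$ $(1\le j\le s)$ be finite surjective morphisms of normal projective varieties of dimension $d\ge1$, and let $H$ be an ample $\Q$-Cartier divisor on $X$. Suppose every $a\in k(X)$ which is a $p$-th power in all the $k(Y_j)$ is a $p$-th power in $k(X)$. Then, with respect to $H$ and the $h_j^*H$,
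$$L_{\max}(\Omega_X)\le p^{d-1}\max\{0,L_{\max}(\Omega_{Y_1}),\dots,L_{\max}(\Omega_{Y_s})\}.$$
\end{theorem}

The hypothesis can always be arranged by replacing $X$ with a purely inseparable cover. For $d\ge2$ it is much weaker than separability. What matters for us is that the constant does not depend on the degrees of the $h_j$. We record two consequences. The first is an inseparable counterpart of the positivity of $-K_X$ in \cite[Theorem 1.1]{CMZ}.

\begin{theorem}\label{thm-nef}
Let $f$ be a surjective endomorphism of a normal projective variety $X$ with $f^*H\equiv qH$, where $H$ is ample and the integer $q>1$ is not a power of $p$. Then there is a universal homeomorphism $u:X'\to X$ from a normal projective variety with $L_{\max}(\Omega_{X'})\le0$ with respect to $u^*H$.
\end{theorem}

\begin{corollary}\label{cor-image}
Let $A\to X$ be a finite surjective morphism, not necessarily separable, from an abelian variety to a non-uniruled normal projective variety. Then $X$ has a universal homeomorphism onto a $Q$-abelian variety.
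\end{corollary}

The proof of Theorem \ref{thm-ineq} uses the second fundamental form of the canonical connection, as do Mehta and Ramanathan \cite{MR} and Langer \cite{La04}. Together with Theorem \ref{thm-nef}, it shows that the separable part of $f$ in Theorem \ref{thm-main} is quasi-\'etale. There is no analogue of Yau's theorem to appeal to at this point. Instead, we construct the abelian variety from the fundamental group, using contraction groups and crystalline companions.

\section{Preliminary results}

\begin{setup}{\bf Notation and terminology.}
Varieties are irreducible, and $F$ is the absolute Frobenius. An open subset is \emph{big} if its complement has codimension at least $2$. Uniruledness allows inseparable parametrizations. So a variety which maps dominantly and generically finitely to a non-uniruled variety is non-uniruled. We write $\alb_X:X\dashrightarrow\Alb(X)$ for the universal rational map to an abelian variety. It is a birational invariant and is regular on $X_{\reg}$ (cf.~\cite[Chapter II]{Lang}).

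Let $h:Y\to X$ be a finite surjective morphism of normal varieties. It factors as a universal homeomorphism $Y\to Y_s$ followed by a separable morphism $Y_s\to X$ with $Y_s$ normal. We call the latter the \emph{separable part} of $h$. We say $h$ is \emph{topologically quasi-\'etale} if its separable part is quasi-\'etale.

For a prime divisor $E\subset Y$, let $s_E(h)$ be the separable degree of the extension of the fraction fields of the strict henselizations at the generic points of $h(E)$ and $E$. It is multiplicative in compositions. It equals $1$ exactly when the separable part is \'etale at the generic point of the image of $E$.
\end{setup}

\begin{lemma}\label{lem-equiv}
Let $\pi:X\dashrightarrow Y$ be a dominant rational map of normal projective varieties, and let $f$, $g$ be surjective endomorphisms of $X$, $Y$ with $\pi\circ f=g\circ\pi$.
\begin{itemize}
\item[(1)] If $f$ is numerically $q$-polarized, so is $g$. The converse holds if $\pi$ is generically finite.
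\item[(2)] If $\pi$ is a morphism with connected fibres and $E\subseteq X$ is closed with $f^{-1}(E)=E$, then $g^{-n}(\pi(E))=\pi(E)$ for some $n>0$.
\item[(3)] If $\pi$ is a morphism, the locus $E$ where it is not quasi-finite satisfies $f^{-1}(E)=E$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) and (2) are \cite[Theorem 6.5 and Lemma 7.5]{CMZ}. For (3), note that $f$ and $g$ are finite. So a curve is contracted by $\pi$ if and only if its image under $f$ is. By going-down, every curve through $f(x)$ is the image of a curve through $x$.
\end{proof}

\begin{lemma}\label{lem-nodiv}
Let $f$ be a topologically quasi-\'etale, numerically $q$-polarized endomorphism of a normal projective variety, with $q$ not a power of $p$. Then no non-empty finite set of prime divisors is stable under $f^{-1}$.
\end{lemma}

\begin{proof}
Such a set is permuted by $f^{-1}$. Hence $(f^n)^*D=mD$ for a prime divisor $D$ and some $n>0$. Comparing degrees gives $m=q^n$. But the ramification index $m$ is a power of $p$, since the separable part of $f^n$ is quasi-\'etale.
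\end{proof}

\begin{lemma}\label{lem-galois}
Suppose a normal projective variety $X$ has a quasi-\'etale cover $X'$ with a universal homeomorphism $X'\to A$ onto an abelian variety. Then $X$ has a universal homeomorphism onto a $Q$-abelian variety.
\end{lemma}

\begin{proof}
Let $X''\to X$ be the Galois closure, with group $G$. By the purity of the branch locus, the separable part of $X''\to A$ is \'etale, so its source is an abelian variety. Thus $X''$ has a universal homeomorphism onto an abelian variety, and is also dominated by one. Hence its Albanese morphism $X''\to A''$ is surjective and a universal homeomorphism. The group $G$ acts on $A''$, and $X\to A''/G$ is a universal homeomorphism. The map $A''\to A''/G$ is separable and topologically quasi-\'etale, so it is quasi-\'etale.
\end{proof}

\begin{setup}\label{slopes}{\bf Slopes.}
Let $X$ be normal projective of dimension $d\ge1$, with function field $K$ and an ample $\Q$-Cartier divisor $H$. Sheaves are torsion free, and sheaves and their maps need only be given on a big open set. Put
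$$\mu(\mathcal E):=\frac{c_1(\mathcal E)\cdot H^{d-1}}{\rk(\mathcal E)\,H^d}.$$
We use the following results of Langer; see \cite[Theorems 2.7 and 6.1]{La04}, and \cite[Section 2]{La21} for normal varieties.

For $e\gg0$, the Harder--Narasimhan filtration of $(F^e)^*\mathcal E$ has strongly semistable quotients. Their slopes divided by $p^e$ are the \emph{limit slopes}
$$L_{\max}(\mathcal E)=\mu_1>\dots>\mu_r=L_{\min}(\mathcal E).$$
The filtration gives subspaces $W_1\subset\dots\subset W_r=\mathcal E\otimes K^{\perf}$, which do not depend on $e$. These data are compatible with pullback by any finite surjective morphism $h$ of normal varieties, if $H$ is replaced by $h^*H$. The limit slopes of $F^*\mathcal E$ and $\mathcal E^\vee$ are the $p\mu_i$ and the $-\mu_i$. The limit slopes of a tensor product are the sums of those of the factors.

Finally, $L_{\max}$ does not increase on passing to a subsheaf, and $L_{\min}$ does not decrease on passing to a quotient. In particular, every map $\mathcal E\to\mathcal E'$ vanishes when $L_{\min}(\mathcal E)>L_{\max}(\mathcal E')$.
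\end{setup}

\section{Proof of Theorem \ref{thm-ineq}}

The positive part of $\Omega_X$ may be defined only over $K^{\perf}$, and it need not be integrable. The next proposition shows that it contains an exact form all the same.

\begin{proposition}\label{prop-exact}
Let $\mu_j$ and $W_j$ be as in \ref{slopes} for $\mathcal E=\Omega_X$, and suppose $\mu_1>0$. Then:
\begin{itemize}
\item[(1)] There are an index $i$ and $a\in K$ with $\mu_i\ge\mu_1/p^{d-1}$ and $0\ne da\in W_i$.
\item[(2)] $\Omega_X$ has a subsheaf $\mathcal G$ with $0<\mu(\mathcal G)\le\mu_1$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $\mu_{r+1}=-\infty$, and let $i$ be the least index with $\mu_i>p\mu_{i+1}$. Then $\mu_i\ge\mu_1/p^{i-1}>0$, and therefore also $\mu_i>2\mu_{i+1}$. If $i=r$, take any $a\notin K^p$ and $\mathcal G=\Omega_X$. So assume $i<r$.

Let $e\ge0$ be minimal such that $W_i$ is defined over $K^{1/p^e}$. It corresponds to a saturated subsheaf $\mathcal H\subset (F^e)^*\Omega_X$, with quotient $\mathcal Q$, and
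$$L_{\min}(\mathcal H)=p^e\mu_i,\qquad L_{\max}(\mathcal Q)=p^e\mu_{i+1}.$$

Suppose $e=0$. Let $\mathcal D=\mathcal Q^\vee\subset T_X$. The Lie bracket induces a linear map $\mathcal D\otimes\mathcal D\to T_X/\mathcal D=\mathcal H^\vee$, which vanishes since $-2\mu_{i+1}>-\mu_i$. The $p$-th power of derivations then induces a linear map $F^*\mathcal D\to\mathcal H^\vee$, which vanishes since $-p\mu_{i+1}>-\mu_i$. By Jacobson's correspondence, the field of constants of $\mathcal D$ has index $p^{\rk\mathcal D}<p^d$ in $K$. So it contains some $a\notin K^p$, and $0\ne da\in W_i$. For (2), take $\mathcal G=\mathcal H$.

Suppose $e>0$. The canonical connection on the Frobenius pullback $(F^e)^*\Omega_X$ induces a linear map $\mathcal H\to\mathcal Q\otimes\Omega_X$. Let $\mathcal G$ be the image of the corresponding map $\mathcal H\otimes\mathcal Q^\vee\to\Omega_X$.

Choose a $p$-basis $x_1,\dots,x_d$ of $K$, and let $\epsilon_j=(F^e)^*dx_j$. These sections are horizontal. After reordering, the generic fibre of $\mathcal H$ has a basis
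$$\epsilon_j+\sum_{m>t}a_{jm}\epsilon_m\qquad(1\le j\le t),\quad a_{jm}\in K.$$
So the generic fibre of $\mathcal G$ is spanned by the $da_{jm}$. By the minimality of $e$, some $a:=a_{jm}$ is not a $p$-th power, that is, $da\ne0$. Moreover,
$$L_{\min}(\mathcal G)\ge p^e(\mu_i-\mu_{i+1})>\max\{0,\mu_{i+1}\}.$$
Hence $\mu(\mathcal G)>0$ and the map $(F^e)^*\mathcal G\to\mathcal Q$ vanishes. The latter gives $da\in W_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ineq}]
Suppose the inequality fails, and take $i$ and $a$ as in Proposition \ref{prop-exact}. Then $\mu_i>L_{\max}(\Omega_{Y_j})$ for every $j$. So the map $h_j^*\Omega_X\to\Omega_{Y_j}$ kills $W_i$, and $d(h_j^*a)=0$. Thus $a$ is a $p$-th power in every $k(Y_j)$, and hence in $k(X)$. This contradicts $da\ne0$.
\end{proof}

\section{Proofs of Theorem \ref{thm-nef} and Corollary \ref{cor-image}}

\begin{proof}[Proof of Theorem \ref{thm-nef}]
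We may assume $H$ is Cartier. Let $K=k(X)$, $d=\dim(X)$ and $\Lambda=\max\{0,L_{\max}(\Omega_X)\}$. Choose a prime $\ell\ne p$ dividing $q$. Factor $f^n$ as
$$X\xrightarrow{h_n}X_n\xrightarrow{u_n}X,$$
where $X_n$ is normal and $k(X_n)$ is the purely inseparable closure of $(f^n)^*K$ in $K$. So $u_n$ is a universal homeomorphism. Polarize $X_n$ by $q^{-n}u_n^*H$, whose pullback by $h_n$ is numerically $H$. Theorem \ref{thm-ineq} applies to $h_n$ and gives $L_{\max}(\Omega_{X_n})\le p^{d-1}\Lambda$.

Suppose $L_{\max}(\Omega_{X_n})>0$. Take $\mathcal G\subseteq\Omega_{X_n}$ as in Proposition \ref{prop-exact}(2), and let the Weil divisor $D$ represent $c_1(\mathcal G)$. The integer $b:=h_n^*D\cdot H^{d-1}$ satisfies
$$0<b\le d\,p^{d-1}\Lambda H^d.$$
Since $u_n$ is purely inseparable, $p^eD=u_n^*D'$ for some $e\ge0$ and some integral Weil divisor $D'$ on $X$. By the projection formula,
$$p^eb=(f^n)^*D'\cdot H^{d-1}=q^n\,D'\cdot H^{d-1}.$$
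So $\ell^n$ divides $b$. This is impossible for $n\gg0$, and we take $X'=X_n$ for such $n$.
\end{proof}

\begin{lemma}\label{lem-zero}
Let $h:Y\to Z$ be a finite surjective morphism of normal projective varieties, and let $H$ be ample on $Z$. Suppose all the limit slopes of $\Omega_Z$ and $\Omega_Y$, with respect to $H$ and $h^*H$, are zero. Then $h$ is topologically quasi-\'etale.
\end{lemma}

\begin{proof}
By \ref{slopes}, sheaves whose limit slopes are all zero are closed under kernels, images, extensions, duals and $F^*$. We use induction on $\deg h$. If $h$ is separable, the ramification divisor $K_Y-h^*K_Z$ is effective of degree zero, so it vanishes.

Otherwise $\mathcal F:=\ker(T_Y\to h^*T_Z)$ is a non-zero foliation closed under $p$-th powers, and $h$ factors through the purely inseparable quotient $\nu:Y\to Y_1:=Y/\mathcal F$. On a big open set there is an exact sequence (cf.~\cite{Ek87})
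$$0\to\mathcal F\to T_Y\to\nu^*T_{Y_1}\to F^*\mathcal F\to0.$$
The limit slopes of $\mathcal F$ and $T_Y/\mathcal F$ are zero, hence so are those of $T_{Y_1}$. Now apply the induction hypothesis to $Y_1\to Z$.
\end{proof}

By bend and break along general complete intersection curves, a non-uniruled normal projective variety $X$ has $\mu(\Omega_X)\ge0$ (cf.~\cite[Theorem II.5.8]{Ko}). So for such $X$, the condition $L_{\max}(\Omega_X)\le0$ forces all the limit slopes to be zero.

\begin{proposition}\label{prop-etale}
Under the assumptions of Theorem \ref{thm-main}, $f$ is topologically quasi-\'etale.
\end{proposition}

\begin{proof}
Take $u:X'\to X$ as in Theorem \ref{thm-nef}. All the limit slopes of $\Omega_{X'}$ are zero. For $e\gg0$, the relative Frobenius $X'\to X'^{(p^e)}$ factors as $v\circ u$. The morphism $v\circ f\circ u:X'\to X'^{(p^e)}$ pulls back the twist of $u^*H$ to a class numerically equal to $p^eq\,u^*H$. By Lemma \ref{lem-zero} it is topologically quasi-\'etale, and hence so is $f$.
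\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-image}]
Let $X'$ be the normalization of $X$ in the purely inseparable closure of $k(X)$ in $k(A)$. Since $\Omega_A$ is trivial, Theorem \ref{thm-ineq} gives $L_{\max}(\Omega_{X'})\le0$. By Lemma \ref{lem-zero}, $A\to X'$ is topologically quasi-\'etale. So the separable part $A_s\to X$ of $A\to X$ is quasi-\'etale. As $A_s$ has a universal homeomorphism onto some $A^{(p^e)}$, Lemma \ref{lem-galois} applies.
\end{proof}

\section{Topologically quasi-\'etale case}

In this section, $k$ is the algebraic closure of a finitely generated field, and $\ell\ne p$ is a prime. Our aim is the following.

\begin{proposition}\label{prop-alb}
Let $f$ be a topologically quasi-\'etale, numerically $q$-polarized endomorphism of a normal projective variety $X$, with $\ell\mid q$. Then there are a quasi-\'etale cover $X'\to X$, to which a positive power of $f$ lifts, and a smooth big open set $U'\subseteq X'$, such that $\alb_{X'}$ contracts no complete curve contained in $U'$.
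\end{proposition}

We need three preparations. The first is group theory, which van Limbeek \cite{vL} has applied to self-embeddings of discrete groups.

\begin{setup}\label{contraction}{\bf Contraction groups.}
Let $G$ be a topologically finitely generated profinite group and $\phi$ an injective continuous endomorphism with open image. Put
$$C:=\{g\in G\mid \phi^n(g)\to1\},\qquad Q:=\bigcap_{n\ge0}\phi^n(G).$$
By Reid \cite{Re}, these subgroups are closed, $G=C\rtimes Q$, and $\phi$ is an automorphism of $Q$.

The direct limit $C_\infty$ of $C\xrightarrow{\phi}C\xrightarrow{\phi}\cdots$ is totally disconnected and locally compact. It contains $C$ as an open subgroup, and $\phi$ extends to a contracting automorphism of it. By Gl\"ockner and Willis \cite[Theorem B]{GW} and Wang \cite{Wa},
$$C_\infty=N\times N'.$$
Here $N$ is the group of $\Q_\ell$-points of a unipotent algebraic group, and $N'$ is the product of a group of finite exponent and finitely many unipotent $\ell'$-adic groups with $\ell'\ne\ell$. Both factors are preserved by all automorphisms of the topological group $C_\infty$.

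The direct limit of $G$ under $\phi$ is $C_\infty\rtimes Q$. So we obtain a continuous homomorphism $G\to N\rtimes\Aut(N)$, and $G$ acts on $\Lie N$ by conjugation.
\end{setup}

Let $\mathcal W$ be a lisse $\overline{\Q}_\ell$-sheaf on a smooth variety over a finite field, with algebraic Frobenius eigenvalues. For a place $v$ of $\overline{\Q}$ over $p$, its \emph{Newton polygon} at a closed point $y$ has the slopes $v(\alpha)/v(\#\kappa(y))$, where $\alpha$ runs over the eigenvalues at $y$. The argument for the next lemma is that of Koshikawa \cite{Kos}.

\begin{lemma}\label{lem-newton}
Let $\mathcal W$ be such a sheaf on a smooth projective curve. Suppose its Newton polygon is constant for every $v$. Then an open subgroup of the geometric fundamental group acts unipotently.
\end{lemma}

\begin{proof}
For each $v$, every irreducible constituent of $\mathcal W$ has an irreducible crystalline companion by Abe \cite[\S4.4]{Abe}. This is an $F$-isocrystal with the same Frobenius polynomials. Its Newton polygons lie on or above the generic one, with the same endpoints (cf.~\cite[Theorem 3.12]{KeN}). Since the polygon of the direct sum is constant, so is the polygon of each constituent. After a constant twist, we may thus assume that $\mathcal W$ is irreducible with determinant of finite order.

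A convergent $F$-isocrystal with constant Newton polygon has a slope filtration (cf.~\cite[Corollary 4.2]{KeN}). As the curve is proper, the companion is irreducible as a convergent $F$-isocrystal. So it has a single slope, which is zero. Hence the Frobenius eigenvalues are units at all places over $p$.

By Lafforgue \cite[Th\'eor\`eme VII.6]{Laf}, the eigenvalues have bounded degree over $\Q$, are units at all other finite places, and have all complex absolute values equal to $1$. So they are roots of unity of bounded order. By Chebotarev's theorem, the trace of $\mathcal W$ takes finitely many values on the fundamental group. As $\mathcal W$ is irreducible, its monodromy is finite by Burnside's theorem.
\end{proof}

\begin{lemma}\label{lem-weight}
Let $U$ be a smooth big open subset of a normal projective variety $X$. Let $B\to U$ be a morphism from a smooth projective curve, such that $B\to\Alb(X)$ is constant. Then every continuous unipotent $\Q_\ell$-representation of $\pi_1(U)$ is trivial on $\pi_1(B)$.
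\end{lemma}

\begin{proof}
This is the usual weight argument. By Kummer theory, $H^1(U,\mu_{\ell^n})=\Cl(X)[\ell^n]$. The group $\Cl(X)$ is an extension of a finitely generated group by the points of an abelian variety dual to $\Alb(X)$ (cf.~\cite{Lang}). So $H_1(U,\Q_\ell)=H_1(\Alb(X),\Q_\ell)$, and $H_1(B,\Q_\ell)\to H_1(U,\Q_\ell)$ is zero.

Descend all the data, with a base point, to a finitely generated field. Its Galois group acts on the Lie algebras $\mathfrak u_B$ and $\mathfrak u_U$ of the $\Q_\ell$-pro-unipotent completions of the two fundamental groups. Both abelianizations are pure of weight $-1$.

The image of $\mathfrak u_B$ lies in the second term of the lower central series of $\mathfrak u_U$. Suppose it lies in the $m$-th term, with $m\ge2$. We get an equivariant map $H_1(B,\Q_\ell)\to\operatorname{gr}^m\mathfrak u_U$. The target is a quotient of $H_1(U,\Q_\ell)^{\otimes m}$, so it is pure of weight $-m$, and the map is zero. By induction, $\mathfrak u_B\to\mathfrak u_U$ is zero.
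\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-alb}]
We may assume $\dim(X)>0$. Put $U=X_{\reg}$. Periodic points are dense by \cite[Theorem 5.1]{Fa}. So after replacing $f$ by a power, it fixes a point $x\in U$. Let $G=\pi_1(U,x)$.

A general complete intersection curve $\Gamma\subset X$ is smooth and lies in $U$. Its preimage in any irreducible finite cover of $X$ is an intersection of ample divisors, hence connected. So $\pi_1(\Gamma)\to G$ is surjective, and $G$ is topologically finitely generated.

By purity, $G$ is also the fundamental group of the big open set $U\cap f^{-1}(U)$. So $f$ induces an endomorphism $\phi$ of $G$. Again by purity, the separable part of $f^n$ is \'etale over $U$. Since universal homeomorphisms do not change fundamental groups, $\phi^n$ is injective, and its image is the open subgroup corresponding to this cover. We use the notation of \ref{contraction} and put $V=\Lie N$.

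\medskip
\emph{Step 1. The representation $V$ extends to a variety over a finite field.}
Descend $(X,f,x)$ to a finitely generated field $k_0$ with algebraic closure $k$. Spread it out to a normal projective family $\mathcal X\to S$ with a finite endomorphism $f$, where $S$ is smooth over a finite field and has function field $k_0$. After shrinking $S$, the map $f$ is topologically quasi-\'etale on $\mathcal X$. Then the separable parts of all the $f^n$ are \'etale over the relative smooth locus $\mathcal U$.

Let $\Pi=\pi_1(U_{k_0},x)=G\rtimes\Gal(k_0^{\mathrm{sep}}/k_0)$. The map $\phi$ extends to $\Pi$ as the identity on the Galois group. So $C$ is normal in $\Pi$, and $\Pi$ acts continuously on $V$. The differential of $\phi|_N$ is an isomorphism of representations $V\cong V\circ\phi$.

The kernel $\Theta$ of the surjection $\Pi\to\pi_1(\mathcal U)$ lies in every $\phi^n(\Pi)$. Hence $\Theta\cap C\subseteq Q\cap C=1$. So the normal subgroups $\Theta$ and $C$ commute, and $\Theta$ acts trivially on $V$. Thus $V$ defines a lisse sheaf $\mathcal V$ on $\mathcal U$, with $f^*\mathcal V\cong\mathcal V$ on $\mathcal U\cap f^{-1}(\mathcal U)$.

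\medskip
\emph{Step 2. An open subgroup of $G$ acts unipotently on $V$.}
Twist each irreducible constituent $\mathcal W$ of $\mathcal V\otimes\overline{\Q}_\ell$ by a constant, so that its determinant has finite order. By Deligne \cite{De}, its Frobenius polynomials have coefficients in one number field. By Kedlaya \cite{Ke2}, it has a crystalline companion on $\mathcal U$ for each place $v$ over $p$. So its Newton polygon for $v$ differs from the generic one exactly on a proper closed subset. Let $\mathcal Z\subset\mathcal U$ be the union of these finitely many subsets.

The pullback $f^*$ permutes the constituents of $\mathcal V\otimes\overline{\Q}_\ell$, and the Newton polygon of $f^*\mathcal W$ at $y$ is that of $\mathcal W$ at $f(y)$. Hence $f^{-1}(\mathcal Z)=\mathcal Z$ on $\mathcal U\cap f^{-1}(\mathcal U)$. By Lemma \ref{lem-nodiv}, the geometric generic fibre $\mathcal Z_k\subset U$ contains no divisor. So we may choose $\Gamma$ disjoint from $\mathcal Z_k$.

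After a dominant base change, $\Gamma$ spreads out to a smooth projective family of curves mapping to $\mathcal U\setminus\mathcal Z$. Lemma \ref{lem-newton} applies to each $\mathcal W$ on a closed fibre $\Gamma_s$ of this family. The action of $\pi_1(\Gamma)$ on $V$ factors through the specialization map to $\pi_1(\Gamma_{\bar s})$. Since $\pi_1(\Gamma)\to G$ is surjective, Step 2 is proved.

\medskip
Let $G'$ be the kernel of the action of $G$ on the semisimplification of $V$. It is open by Step 2, and $\phi(G')\subseteq G'$ because $V\cong V\circ\phi$. Let $U'\to U$ be the corresponding cover, and $X'$ the normalization of $X$ in $k(U')$. Then $X'\to X$ is quasi-\'etale, $U'$ is big in $X'$, and $f$ lifts to $X'$.

\medskip
\emph{Step 3. The polarization comes from a unipotent quotient of $G'$.}
Fix an isomorphism $\Z_\ell(1)\cong\Z_\ell$. Replacing $H$ by a multiple, we may assume $f^*H-qH$ is algebraically trivial. Then $(f^n)^*c_1(H)=0$ in $H^2(X,\Z/\ell^n)$, because $\ell\mid q$. So the class of $H$ in $H^2(U,\Z/\ell^n)$ dies on a finite \'etale cover, namely on the separable part of $f^n$.

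The map $H^2(G,\Z/\ell^n)\to H^2(U,\Z/\ell^n)$ is injective, and its image consists of the classes with this property. The same holds for big open subsets of $U$. In the limit, $c_1(H)$ gives a class $c\in H^2(G,\Z_\ell)$ with $\phi^*c=qc$. Let
$$1\to\Z_\ell\to\widetilde G\to G\to1$$
be the corresponding central extension. Then $\phi$ lifts to an injective endomorphism of $\widetilde G$ with open image, which is multiplication by $q$ on $\Z_\ell$.

Apply \ref{contraction} to $\widetilde G$. As $\ell\mid q$, we have $\Z_\ell\subseteq\widetilde C$. The surjection $\widetilde G\to G$ respects the two semidirect decompositions, so $\widetilde C/\Z_\ell=C$ and $\widetilde C_\infty/\Q_\ell=C_\infty$. Every continuous homomorphism $\Q_\ell\to\widetilde N'$ is trivial. Hence $\Q_\ell\subseteq\widetilde N$ and $\widetilde N/\Q_\ell=N$.

Let $P$ be the semidirect product of $\widetilde N$ with the group of its automorphisms fixing $\Q_\ell$ pointwise. This is a linear algebraic group over $\Q_\ell$. We have continuous homomorphisms
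$$\widetilde\rho:\widetilde G\to P,\qquad \rho:G\to P/\Q_\ell,$$
and $\widetilde\rho$ restricts to the inclusion $\Z_\ell\subset\Q_\ell$. An element of $P$ which is unipotent on $V=\Lie\widetilde N/\Q_\ell$ is itself unipotent. So $\rho|_{G'}$ is a unipotent representation.

Now let $B$ be the normalization of a complete curve in $U'$ contracted by $\alb_{X'}$. By Lemma \ref{lem-weight}, $\rho$ is trivial on $\pi_1(B)$. So $\widetilde\rho$ maps the pullback of $\widetilde G$ over $\pi_1(B)$ to $\Q_\ell$, extending the inclusion of $\Z_\ell$. This means that $c$ vanishes in $H^2(\pi_1(B),\Q_\ell)$. Hence the pullback of $H$ to $B$ has degree zero, which contradicts the ampleness of $H$.
\end{proof}

\section{Non-uniruled case and the proof of Theorem \ref{thm-main}}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By Lemma \ref{lem-galois}, it suffices to prove (1). We may assume that $k$ is the algebraic closure of a finitely generated field and that $d=\dim(X)>0$.

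Consider the quasi-\'etale covers $X'\to X$ to which a positive power of $f$ lifts. Choose one for which the closure $Z$ of the image of $\alb_{X'}$ has the largest dimension, and replace $f$ by that power. The lifting induces an endomorphism $g$ of $A:=\Alb(X')$ with $g(Z)=Z$. Since $Z$ lies in no translate of a proper abelian subvariety, $g$ is an isogeny $g_0$ followed by a translation.

Let $W$ be the normalization of the graph of $\alb_{X'}$, with projections $W\to X'$ and $\alpha:W\to A$. Then $f$ lifts to an endomorphism $f_W$ of $W$. It is numerically $q$-polarized by Lemma \ref{lem-equiv}, and topologically quasi-\'etale by Proposition \ref{prop-etale}.

\medskip
\emph{Step 1. $Z=A$.}
We argue as in Pink and Roessler \cite[Proposition 5.3]{PR}. Let $B$ be the reduced stabilizer of $Z$ under translations. Then $g_0(B)\subseteq B$, so $g$ descends to an endomorphism $\bar g$ of $A/B$. No non-zero translation preserves the image $\bar Z$ of $Z$. Two points with the same image under $\bar g$ differ by an element of a fixed finite group. Hence $\bar g|_{\bar Z}$ is generically injective, and its degree is a power of $p$. By Lemma \ref{lem-equiv}(1), this degree is $q^{\dim(\bar Z)}$. So $\bar Z$ is a point, and $Z=A$. In particular, $g$ is numerically $q$-polarized.

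\medskip
\emph{Step 2. $\dim(A)=d$.}
Apply Proposition \ref{prop-alb} to $(W,f_W)$, obtaining $W'\to W$ and $U'\subseteq W'$. The normalization of $X'$ in $k(W')$ is a quasi-\'etale cover of $X$ to which a power of $f$ lifts. By the choice of $X'$, the image of $\alb_{W'}$ is therefore generically finite over $A$. So $\alb_{W'}$ is constant on each component of a general fibre of $W'\to A$.

The complement of $U'$ has codimension at least $2$ in such a fibre. If $\dim(A)<d$, the fibre thus contains a complete curve lying in $U'$. This contradicts Proposition \ref{prop-alb}.

\medskip
\emph{Step 3. The extension $k(W)/k(A)$ is purely inseparable.}
Let $W\to T\xrightarrow{\tau}A$ be the Stein factorization of $\alpha$, so that $T$ is the normalization of $A$ in $k(W)$. Then $f_W$ descends to a numerically $q$-polarized endomorphism $f_T$. By Proposition \ref{prop-etale}, both $f_T$ and $g$ are topologically quasi-\'etale. From $\tau\circ f_T=g\circ\tau$ we get
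$$s_E(\tau)=s_{f_T(E)}(\tau)$$
for every prime divisor $E\subset T$. So the finite set of those $E$ with $s_E(\tau)>1$ is stable under $f_T^{-1}$. It is empty by Lemma \ref{lem-nodiv}.

By purity, the separable part of $\tau$ is an \'etale cover of $A$, so its source is an abelian variety. It is trivial by the universal property of $A$. Thus $\tau$ is a universal homeomorphism, and $\alpha$ has connected fibres.

\medskip
\emph{Step 4. The morphisms $W\to A$ and $W\to X'$ are finite.}
Otherwise, Lemma \ref{lem-equiv}(3) gives a non-empty proper closed set $E\subset W$ with $f_W^{-1}(E)=E$. Let $D$ be an irreducible component of $\alpha(E)$. By Lemma \ref{lem-equiv}(2), $g^{-n}(D)=D$ for some $n>0$.

All the fibres of $g^n$ have the same cardinality. So $g^n$ and $g^n|_D$ have the same separable degree, and the ratio $q^{n(d-\dim(D))}$ of their degrees is a power of $p$. This is impossible, since $\dim(D)<d$.

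\medskip
Hence $W=X'$, and $\alpha$ is a universal homeomorphism.
\end{proof}

\begin{remark}\label{rmk-ample}
Let $A$ be an abelian variety, and let $X$ be its normalization in a field between $k(A)$ and $k(A)^{1/p}$. Multiplication by $pm$ has zero differential, so it pulls $k(A)^{1/p}$ back into $k(A)$. Therefore it lifts to a $p^2m^2$-polarized endomorphism of $X$, for any $m\ge1$. Suppose $\dim(A)\ge2$ and $X$ is obtained by extracting the $p$-th root of a general section of $pL$, with $L$ sufficiently ample. Then $K_X$ is the pullback of $(p-1)L$. So $K_X$ is ample, and $X$ is not $Q$-abelian.
\end{remark}

\section{Invariant subfields and the proof of Theorem \ref{thm-tower}}

The next lemma is a form of Nakayama's Chow reduction \cite{Na}. We include a proof, since our maps may be inseparable.

\begin{lemma}\label{lem-chow}
Let $f$ be a numerically $q$-polarized endomorphism of a normal projective variety $X$. Let $k\subseteq L\subseteq k(X)$ be a subfield, algebraically closed in $k(X)$, with $f^*L\subseteq L$. Then $f$ descends to a numerically $q$-polarized endomorphism of some normal projective variety $Y$ with $k(Y)=L$.
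\end{lemma}

\begin{proof}
Choose a smooth variety $Y^\circ$ with function field $L$. Shrink it so that the closure of the graph in $X\times Y^\circ$ is flat over $Y^\circ$, and its fibres are irreducible with pairwise distinct supports. Let $r$ be their dimension. The Chow forms of the fibres give an injective morphism from $Y^\circ$ to a projective space. Let $Y$ be the normalization in $L$ of the closure of its image. Each $y\in Y$ determines an effective $r$-cycle $Z_y$ on $X$, and the map $y\mapsto Z_y$ has finite fibres.

Let $g:Y\dashrightarrow Y$ be induced by $f$. For general $y$, the map $f$ sends the support of $Z_y$ onto that of $Z_{g(y)}$. Comparing degrees gives $f_*Z_y=q^rZ_{g(y)}$. Proper pushforward commutes with specialization of cycles. So $f_*Z_y=q^rZ_{y'}$ for every point $(y,y')$ in the closure of the graph of $g$. Thus this closure is finite and birational over $Y$, and $g$ is a morphism by normality. Now apply Lemma \ref{lem-equiv}(1).
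\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-tower}]
If $X$ is not uniruled, apply Theorem \ref{thm-main}. Otherwise, let $L$ be the function field of the base of the maximal rationally chain connected fibration (cf.~\cite[Theorem IV.5.2]{Ko}). It is algebraically closed in $k(X)$ and has smaller transcendence degree.

We claim that $f^*L\subseteq L$. To check this, we may extend $k$ and assume it is uncountable. A very general fibre then contains every rational curve which meets it. So $f$ maps a very general fibre into a fibre. Hence the elements of $f^*L$ are constant on very general fibres, and lie in $L$. We conclude by Lemma \ref{lem-chow} and induction on the dimension.
\end{proof}

\section{Frobenius case and the proof of Theorem \ref{thm-frob}}

In this section, $X$ and $f$ are as in Theorem \ref{thm-frob}, with $f^*H\equiv qH$ and $H$ very ample. Let $K=k(X)$ and $d=\dim(X)$. Define a field endomorphism $\gamma$ of $K^{\perf}$, and subfields $M_n$ and $M$ of $K$, by
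$$\gamma(a):=(f^*a)^{1/q},\qquad M_n:=\bigcap_{j=0}^n\gamma^j(K),\qquad M:=\bigcap_{n\ge0}M_n.$$
Note that $\gamma$ acts on $k$ by $\lambda\mapsto\lambda^{1/q}$.

\begin{lemma}\label{lem-frob}
The field $M$ is the function field of some $Y=Y_0\otimes k$ which satisfies Theorem \ref{thm-frob}(1).
\end{lemma}

\begin{proof}
We have $M\subseteq\gamma(M)$, that is, $M^q\subseteq f^*M$. These two fields have the same transcendence degree, so $f^*M$ is algebraic over $M$. Hence the algebraic closure $L$ of $M$ in $K$ satisfies $f^*L\subseteq L$. Let $Y'$ be the model of $L$ given by Lemma \ref{lem-chow}, with $Y'=X$ if $L=K$. Then
$$[L:f^*L]=q^{\dim(Y')}=[L:L^q].$$
Multiplying by $[L:M]$ gives $[L:f^*M]=[L:M^q]$. So $\gamma(M)=M$.

Let $M'$ be the separable closure of $M$ in $K$. Then $\gamma(M')$ is a separable extension of $M$ inside $K^{\perf}$, of the same degree as $M'$. So $\gamma(M')=M'$, which forces $M'=M$. Thus $L/M$ is purely inseparable. There is therefore a universal homeomorphism $Y'\to Y$ onto a normal projective variety with function field $M$, and $f$ descends to a numerically $q$-polarized endomorphism $f_Y$ of $Y$.

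Since $f^*M=M^q$, the map $\gamma$ is the pullback by a semilinear automorphism of the scheme $Y$. We write $\gamma$ also for its action on line bundles. There is an ample line bundle $\mathcal L$ with $\gamma(\mathcal L)\otimes\mathcal L^{-1}\in\Pic^0(Y)$. On the abelian variety $\Pic^0(Y)_{\mathrm{red}}$, the map $\gamma^{-1}$ is a relative Frobenius followed by an isomorphism. So $1-\gamma^{-1}$ is surjective. After changing $\mathcal L$, we may thus assume that $\gamma(\mathcal L)\cong\mathcal L$ and that $\mathcal L$ is very ample.

Now $\gamma^{-1}$ is a bijective $q$-semilinear operator on $H^0(Y,\mathcal L)$. By Lang's theorem, it fixes a basis. In the embedding given by this basis, $f_Y$ raises each coordinate to the $q$-th power. So $Y$ is defined over $\FF_q$, and $f_Y$ is its Frobenius.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-frob}]
(1) is Lemma \ref{lem-frob}.

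For (2), note that $(f^n)^*K\subseteq M_n\subseteq((f^n)^*K)^{1/q^n}$. So $f^n$ factors as
$$X\xrightarrow{h_n}X_n\xrightarrow{u_n}X,$$
where $X_n$ is normal, $k(X_n)=M_n$, and $u_n$ is a universal homeomorphism. Polarize $X_n$ by $H_n:=q^{-n}u_n^*H$.

For $0\le j\le n$, let $V_j$ be the normalization of $X_n$ in $\gamma^j(K)$. The map $\gamma^j$ identifies $V_j$ with $X$ as a scheme. Under this identification, the composite $V_j\to X_n\to X$ becomes $f^{n-j}$ composed with the absolute $q^j$-Frobenius. So the pullback of $H_n$ to $V_j$ corresponds numerically to $H$, and $L_{\max}(\Omega_{V_j})=L_{\max}(\Omega_X)$.

If $a\in M_n$ is a $p$-th power in every $\gamma^j(K)$ with $j\le n$, then $a^{1/p}\in M_n$. Hence Theorem \ref{thm-ineq} bounds $L_{\max}(\Omega_{X_n})$ independently of $n$. In particular, there is an integer $b>0$ such that
$$h_n^*K_{X_n}\cdot H^{d-1}\le b\quad\text{for all }n.$$

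Fix $m$, and let $a\in M_n$ be a ratio of sections of $mK_{X_n}$. As a function on $X$, it has a polar divisor of degree at most $mb$. In the embedding by $H$, a prime divisor of degree $\delta$ lies on a hypersurface of degree $\delta$ not containing $X$. So $a=s/t$ with $s,t\in R:=H^0(X,mbH)\subset K$. The space $R$ does not depend on $n$.

Consider the decreasing sequence of sets
$$\Sigma_n:=\{(s,t)\in R\times(R\setminus\{0\})\mid s/t\in M_n\}.$$
The condition $s/t\in M_n$ is equivalent to $s\otimes t=t\otimes s$ in $K\otimes_{M_n}K$, which is $k$-bilinear in $(s,t)$. So each $\Sigma_n$ is Zariski closed, and the sequence stabilizes. For $n\gg0$, every ratio of sections of $mK_{X_n}$ therefore lies in $M$.

The map $X_n\xrightarrow{u_n}X\dashrightarrow Y$ corresponds to the subfield $(f^n)^*M=M^{q^n}$ of $M_n$. So the elements of $M$ are constant on its general fibres. This proves (2), with $X'=X_n$.

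For (3), take $m=12$, and let $S\to X'$ be a resolution. Then $H^0(S,12K_S)\subseteq H^0(X',12K_{X'})$. If $\kappa(S)\ge1$, the image of the $12$-canonical map of $S$ has dimension $\kappa(S)$, by \cite{CL} for $\kappa(S)=1$ and by \cite{Ek88} for $\kappa(S)=2$. So (3) follows from (2).
\end{proof}

\begin{remark}\label{rmk-mixed}
When $q$ is a power of $p$, the Frobenius and isogenies can be combined in ways other than by products. In the moduli space of principally polarized abelian threefolds, the locus of $p$-rank zero is complete of pure dimension $3$, and the supersingular locus has dimension $2$ (cf.~\cite{Oo, LO}). So there is a principally polarized abelian scheme $\mathcal B$, over a smooth projective curve over a finite field, whose fibres have $p$-rank zero and non-constant Newton polygon.

Let $X$ be the fifth fibre power of $\mathcal B$. Take $\theta\in\mathrm O_5(\Z[1/p])$ of infinite order, and $e$ such that $p^e\theta$ is integral. The kernel of $[p^e]$ is infinitesimal. So for suitably large $q$, the $q$-Frobenius of $X$ factors as $\Psi\circ[p^e]$. The maps $[p^e]$ and $p^e\theta$ both multiply the symmetric rigidified product polarization by $p^{2e}$, and both fix the classes pulled back from the curve. Hence $f:=\Psi\circ(p^e\theta)$ is numerically $q$-polarized. It covers the Frobenius of the curve, and it differs from the Frobenius of $X$ by a quasi-isogeny of infinite order. The family is not isogenous to a constant one after any finite base change.
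\end{remark}

\begin{thebibliography}{CMZ}

\bibitem[Abe]{Abe} T.~Abe, Langlands correspondence for isocrystals and the existence of crystalline companions for curves, J. Amer. Math. Soc. \textbf{31} (2018), 921--1057.

\bibitem[CMZ]{CMZ} P.~Cascini, S.~Meng and D.-Q.~Zhang, Polarized endomorphisms of normal projective threefolds in arbitrary characteristic, Math. Ann. \textbf{378} (2020), 637--665.

\bibitem[CL]{CL} F.~Catanese and B.~Li, Enriques' classification in characteristic $p>0$: the $P_{12}$-theorem, Nagoya Math. J. \textbf{235} (2019), 201--226.

\bibitem[De]{De} P.~Deligne, Finitude de l'extension de $\Q$ engendr\'ee par des traces de Frobenius, en caract\'eristique finie, Mosc. Math. J. \textbf{12} (2012), 497--514.

\bibitem[Ek1]{Ek87} T.~Ekedahl, Foliations and inseparable morphisms, Proc. Sympos. Pure Math. \textbf{46}, Part 2 (1987), 139--149.

\bibitem[Ek2]{Ek88} T.~Ekedahl, Canonical models of surfaces of general type in positive characteristic, Publ. Math. IH\'ES \textbf{67} (1988), 97--144.

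\bibitem[Fa]{Fa} N.~Fakhruddin, Questions on self maps of algebraic varieties, J. Ramanujan Math. Soc. \textbf{18} (2003), 109--122.

\bibitem[GW]{GW} H.~Gl\"ockner and G.~A.~Willis, Classification of the simple factors appearing in composition series of totally disconnected contraction groups, J. Reine Angew. Math. \textbf{643} (2010), 141--169.

\bibitem[GKP]{GKP} D.~Greb, S.~Kebekus and T.~Peternell, \'Etale fundamental groups of Kawamata log terminal spaces, flat sheaves, and quotients of abelian varieties, Duke Math. J. \textbf{165} (2016), 1965--2004.

\bibitem[Ke1]{KeN} K.~S.~Kedlaya, Notes on isocrystals, J. Number Theory \textbf{237} (2022), 353--394.

\bibitem[Ke2]{Ke2} K.~S.~Kedlaya, \'Etale and crystalline companions, II, arXiv:2008.13053.

\bibitem[Ko]{Ko} J.~Koll\'ar, Rational curves on algebraic varieties, Springer, 1996.

\bibitem[Kos]{Kos} T.~Koshikawa, Overconvergent unit-root $F$-isocrystals and isotriviality, Math. Res. Lett. \textbf{24} (2017), 1707--1727.

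\bibitem[Laf]{Laf} L.~Lafforgue, Chtoucas de Drinfeld et correspondance de Langlands, Invent. Math. \textbf{147} (2002), 1--241.

\bibitem[Lang]{Lang} S.~Lang, Abelian varieties, Springer, 1983.

\bibitem[La1]{La04} A.~Langer, Semistable sheaves in positive characteristic, Ann. of Math. \textbf{159} (2004), 251--276.

\bibitem[La2]{La21} A.~Langer, On smooth projective D-affine varieties, Int. Math. Res. Not. (2021); arXiv:1906.00227.

\bibitem[LO]{LO} K.-Z.~Li and F.~Oort, Moduli of supersingular abelian varieties, Lecture Notes in Math. \textbf{1680}, Springer, 1998.

\bibitem[MR]{MR} V.~B.~Mehta and A.~Ramanathan, Homogeneous bundles in characteristic $p$, Lecture Notes in Math. \textbf{997} (1983), 315--320.

\bibitem[MZ]{MZ} S.~Meng and D.-Q.~Zhang, Building blocks of polarized endomorphisms of normal projective varieties, Adv. Math. \textbf{325} (2018), 243--273.

\bibitem[Na]{Na} N.~Nakayama, Intersection sheaves over normal schemes, J. Math. Soc. Japan \textbf{62} (2010), 487--595.

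\bibitem[NZ]{NZ} N.~Nakayama and D.-Q.~Zhang, Polarized endomorphisms of complex normal varieties, Math. Ann. \textbf{346} (2010), 991--1018.

\bibitem[Oo]{Oo} F.~Oort, Subvarieties of moduli spaces, Invent. Math. \textbf{24} (1974), 95--119.

\bibitem[PR]{PR} R.~Pink and D.~Roessler, On $\psi$-invariant subvarieties of semiabelian varieties and the Manin--Mumford conjecture, J. Algebraic Geom. \textbf{13} (2004), 771--798.

\bibitem[Rai]{Rai} A.~Rai, A note on varieties of non-negative Kodaira dimension with polarized self maps, arXiv:2601.17242.

\bibitem[Re]{Re} C.~D.~Reid, Endomorphisms of profinite groups, Groups Geom. Dyn. \textbf{8} (2014), 553--564.

\bibitem[vL]{vL} W.~van Limbeek, Structure of normally and finitely non-co-Hopfian groups, arXiv:1710.02179.

\bibitem[Wa]{Wa} J.~S.~P.~Wang, The Mautner phenomenon for $p$-adic Lie groups, Math. Z. \textbf{185} (1984), 403--412.

\end{thebibliography}

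\end{document}
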